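# Sine statistics in the bulk for random subframes of deterministic tight frames

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Gram matrix of a uniformly random subset of a deterministic tight frame, when the dimension, the frame size and the subset size grow proportionally. For every real equiangular tight frame, we show that the eigenvalues near each fixed bulk energy converge to the GOE sine process. The same holds for random submatrices of any real Hadamard matrix, and the GUE limit holds for random submatrices of the discrete Fourier transform. We also prove the optimal local law and eigenvector delocalization in the bulk. The proof adapts the Lindeberg swapping scheme of Fan and Johnstone, with a random order of swaps taking the place of random matrix entries.

## 1. Introduction

Let $X\in\mathbb C^{N\times M}$ be a deterministic matrix with orthonormal columns and rows of equal length, so that its rows form a tight frame. Let $T$ be the diagonal indicator matrix of a uniformly random set $S\subset\{1,\dots,N\}$ of size $k$. We study $X^*TX$ on the scale of its eigenvalue spacing, when $k\asymp M\asymp N$. Its non-zero eigenvalues are those of the principal submatrix $P_S$ of the projection $P=XX^*$.

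This model contains at most $N$ random bits. Our main result is that these suffice to produce Wigner–Dyson statistics.

**Theorem (Informal).** *Suppose the frame is real and equiangular, or more generally that $P$ is incoherent and the matrix $(|P_{ij}|^2)_{i\ne j}$ is close to constant in operator norm. Then at each energy in the bulk, the rescaled eigenvalues of $P_S$ converge to the $\mathrm{Sine}_\beta$ process. Here $\beta=1$ if $P$ is real, and $\beta=2$ if the matrix $(P_{ij}^2)_{i\neq j}$ has small norm.*

Theorem 2.4 gives the precise statement.

The question arises in two settings. In coding and compressed sensing, $P_S$ describes a frame after random erasures. Haikin, Zamir and Gavish [HZG17] proposed, on numerical evidence, that for equiangular tight frames and several related frames the spectrum of $P_S$ cannot be distinguished from that of the Jacobi (MANOVA) ensemble. They tested the global law, the extreme eigenvalues and rates of convergence. We address this universality hypothesis at the level of individual bulk eigenvalues. In the second setting, $P$ comes from a Paley conference matrix, and $P_S$ encodes a random induced subgraph of the Paley graph. Such subgraphs serve as a model in work on its clique number [Kun23b].

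The global law of $P_S$ is Wachter's distribution [Wac80]. This was proved for Fourier submatrices in [Far11], for conference matrices in [MMP19], and for all incoherent tight frames in [Kun23a]; see also [AF14]. These results concern intervals containing of order $N$ eigenvalues. Local results are available for models with much more randomness: Haar distributed projections [Col05], MANOVA matrices with independent entries [EF13], and covariance matrices of independent vectors with concentrated quadratic forms [FMPW26, MM26]. The last hypothesis fails for a vector drawn from a frame, which takes only $N$ values. To our knowledge, neither bulk universality nor a local law on the optimal scale was known for any deterministic frame. We prove both.

**Remark 1.1.** Some conditions beyond incoherence are needed. For a direct sum of two equiangular frames, the eigenvalues of the two blocks do not repel. For a frame built from a skew conference matrix, the spectrum of $P_S$ is symmetric about its center, so the limit there is not $\mathrm{Sine}_2$. We do not treat such frames, nor the spectral edges.

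### 1.1. Strategy of proof

Fan and Johnstone [FJ22], building on [LS16], analyze $X'TX$ for random $X$ by changing one diagonal entry of $T$ at a time. With each swap they move the spectral parameter by $O(1/N)$, so that the two changes in the resolvent cancel to leading order after averaging over a row of $X$.

Our $X$ is fixed. We start from $T=\mathrm{Id}$ and swap entries from 1 to 0 in a uniformly random order. The same cancellation then occurs after averaging over *which* entry is swapped, and the resolvent is almost a martingale. We use this in three stages.

First, we run the whole sequence to prove the local law (Section 4). The quadratic variation of an entry $G_{xy}$ involves $\sum_i|G_{xi}|^2|G_{iy}|^2$, and the Ward identity alone does not close the estimate. We close it by showing that the matrix $(|G_{xy}|^2)_{x\ne y}$ stays nearly constant in operator norm.

Second, we use the last $N^c$ swaps to show that, for a random $i\in S$, the entry $G_{ii}$ behaves on the microscopic scale like a quadratic form in a Gaussian vector (Theorem 5.1).

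Third, we examine a single swap from both sides. Deleting an index is described by Gaussian integration by parts, and restoring it by an exact identity coming from $P^2=P$. Together these give the microscopic loop equations, which determine the limit by a recent theorem of Bourgade and Huang [BH26].

Several ingredients have precedents. The first stage is a discrete form of the method of characteristics [HL19, vSW19]. A related flow for Erdős–Rényi graphs is combined with [BH26] in [HK26], and the matrix $(|G_{xy}|^2)$ is followed along a flow for band matrices in [DY24]. The second stage plays the role of the eigenvector moment flow [BY17]. The Gaussian model for a deletion is the transition of the bead process [NV21], and loop equations for a single transition appear in [GH24].

## 2. Model and results

### 2.1. Deterministic spectral law

Let $P\in\mathbb C^{N\times N}$ be an orthogonal projection whose diagonal entries all equal $\gamma=M/N$. Set
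$$B=\frac{P-\gamma\,\mathrm{Id}}{\sqrt{\gamma(1-\gamma)}},\qquad b=\frac{1-2\gamma}{\sqrt{\gamma(1-\gamma)}},\qquad \phi(z)=1+bz-z^2 .$$
Then $B$ has zero diagonal and $\phi(B)=0$. Let $S$ be a uniformly random subset of size $k=pN$, and let $\lambda_1,\dots,\lambda_k$ be the eigenvalues of $B_S$.

In this normalization, Wachter's law has density
$$\varrho(E)=\frac{\sqrt{(E_+-E)(E-E_-)}}{2\pi p\,\phi(E)}\quad\text{on }(E_-,E_+),\qquad E_\pm=pb\pm2\sqrt{p(1-p)} .$$
It may also have atoms at the zeros of $\phi$, which lie outside $(E_-,E_+)$. Its Stieltjes transform is
$$m(z)=\frac{\sqrt{(z-E_+)(z-E_-)}-pb-(1-2p)z}{2p\,\phi(z)},$$
and it solves
$$-\frac1{m}=z+\frac p{1-p}\big(\phi(z)m+b-z\big).\tag{2.1}$$

Fix a constant $\tau>0$ and let
$$\mathbf D=\{E+\mathrm i\eta:\ E_-+\tau\le E\le E_+-\tau,\ 0<\eta\le2\}.$$
For $\gamma,p\in[\tau,1-\tau]$, we have $|m|\asymp\operatorname{Im}m\asymp1$ on $\mathbf D$, and $m$ is Lipschitz there in $(z,p)$. We write $m(E)$ for the boundary value. Since $\tau$ is arbitrary, results stated on $\mathbf D$ also hold for nearby $z$ and $p$.

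### 2.2. Assumptions and local law

We write $\circ$ for the entrywise product and $J$ for the all-ones matrix.

**Assumption 2.1.** We have $\gamma,p\in[\tau,1-\tau]$. For each $\varepsilon>0$ and all large $N$,
$$\max_{i,j}|B_{ij}|\le N^{-1/2+\varepsilon},\qquad \|B\circ\bar B-J/N\|\le N^{-1/2+\varepsilon}.$$

**Assumption 2.2.** Either $B$ is real, in which case $\beta=1$, or $\|B\circ B\|\le N^{-1/2+\varepsilon}$ for each $\varepsilon>0$ and all large $N$, in which case $\beta=2$.

Let $G_S(z)=(B_S-z)^{-1}$. The symbol $\prec$ denotes a bound up to a factor $N^\varepsilon$ with overwhelming probability; see Section 3.1.

**Theorem 2.3 (Local law).** *Suppose Assumption 2.1 holds. Uniformly over $z=E+\mathrm i\eta\in\mathbf D$ with $\eta\ge1/N$,*
$$\max_{x,y\in S}\big|(G_S)_{xy}-m\,\delta_{xy}\big|\prec\frac1{\sqrt{N\eta}},\qquad \Big|\frac1k\operatorname{Tr}G_S-m\Big|\prec\frac1{N\eta}.\tag{2.2}$$
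*All unit eigenvectors $\psi$ of $B_S$ with eigenvalue in $[E_-+\tau,E_+-\tau]$ satisfy $\|\psi\|_\infty\prec N^{-1/2}$.*

### 2.3. Sine statistics

We normalize $\mathrm{Sine}_\beta$ to have intensity $1/\pi$. For $\beta=1$ and $2$ it is the bulk limit of the GOE and GUE.

**Theorem 2.4.** *Suppose Assumptions 2.1 and 2.2 hold. Let $E\in[E_-+\tau,E_+-\tau]$ be deterministic, possibly depending on $N$. Then as $N\to\infty$,*
$$\sum_{\alpha=1}^k\delta_{\pi k\varrho(E)(\lambda_\alpha-E)}\longrightarrow\mathrm{Sine}_\beta$$
*in law for the vague topology. The correlation measures of every order also converge vaguely.*

No average over $E$ is taken.

### 2.4. Application to structured frames

The following cases are verified in Appendix A.

**Corollary 2.5.** *For $\gamma,p\in[\tau,1-\tau]$, the convergence in law of Theorem 2.4 holds for:*

*(a) every real equiangular tight frame, with $\beta=1$;*

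*(b) $q^{-1/2}$ times the $\pm1$ adjacency matrix of a random induced subgraph of the Paley graph on $\mathbb F_q$, $q\equiv1\pmod 4$, with $b=0$ and $\beta=1$;*

*(c) the matrix $P_S=U_{R,S}^*U_{R,S}$, where $U_{R,S}$ is a uniformly random $M\times k$ submatrix of a normalized real Hadamard matrix ($\beta=1$) or of the unitary Fourier matrix of $\mathbb Z/N\mathbb Z$ ($\beta=2$).*

## 3. Preliminaries and tools

### 3.1. Notation and stochastic domination

Matrices indexed by a subset are extended by zero when needed. We write $\|\cdot\|$ for the operator or Euclidean norm and $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm. Also $\operatorname{Im}A=(A-A^*)/2\mathrm i$, $|A|=(A^*A)^{1/2}$, and $A^\circ$ is the off-diagonal part of $A$.

We write $\xi\prec\Psi$ or $\xi=O_\prec(\Psi)$ if $\mathbb P[|\xi|>N^\varepsilon\Psi]\le N^{-D}$ for all fixed $\varepsilon,D>0$ and large $N$. All quantities below are polynomially bounded and polynomially Lipschitz in their spectral parameters. Hence such bounds hold simultaneously in those parameters, and pass to expectations when $\Psi$ is deterministic.

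### 3.2. Entrywise products

Let $\|A\|_{\rm S}$ be the infimum of $\max_x\|u_x\|\max_y\|v_y\|$ over representations $A_{xy}=\langle u_x,v_y\rangle$. Then $|A_{xy}|\le\|A\|_{\rm S}$, and Schur's inequality states
$$\|A\circ A'\|\le\|A\|_{\rm S}\|A'\|.\tag{3.1}$$
For $A\succeq0$ we have $\|A\|_{\rm S}=\max_xA_{xx}$, and $A'\mapsto A\circ A'$ preserves the positive semidefinite order.

Let $[A]=\min_{c\in\mathbb C}\|A-cJ\|$, computed on the index set of $A$. This seminorm does not increase on passing to a principal submatrix. It satisfies
$$[A^2]\le(\|A\|+2[A])\,[A].\tag{3.2}$$
Indeed, write $A=c\Pi+A'$, where $\Pi$ projects onto constant vectors and $\|A'\|=[A]$. Modulo multiples of $\Pi$, the square equals $c(\Pi A'\Pi^\perp+\Pi^\perp A'\Pi)+A'^2$. The block off-diagonal matrix in parentheses has norm at most $[A]$, and $|c|\le\|A\|+[A]$.

### 3.3. Martingale and Gronwall bounds

A scalar martingale with at most $N$ steps, increments bounded by a deterministic $R$, and predictable quadratic variation $V$ has maximum $O_\prec(\sqrt V+R)$. This is Freedman's inequality [Fre75] with a dyadic decomposition of $V$. An $N\times N$ matrix martingale whose increments have norms at most deterministic numbers $R_l$ has norm $O_\prec((\sum_l R_l^2)^{1/2})$, by the matrix Azuma inequality [Tro12].

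**Lemma 3.1.** *Let $d_l=d_n+l-n$ with $d_n\ge1$, and let $\kappa_l\ge0$ satisfy $\sum_l\kappa_l\le C$. Suppose that for $n\le j\le N$,*
$$0\le u_j\le A/d_j+\sum_{l>j}(d_l^{-1}+\kappa_l)u_l .$$
*Then $u_n\le C'A(\log N)/d_n$.*

*Proof.* Put $c_l=d_l^{-1}+\kappa_l$. Iteration gives $u_n\le A/d_n+\sum_{l>n}c_l(A/d_l)\prod_{n<j<l}(1+c_j)$. The product is at most $e^Cd_l/d_n$. ∎

### 3.4. Resolvent identities

For $G=G_S(z)$ and $i\in S$, the Schur complement formula gives
$$G_{S\setminus i}=G-\frac{Ge_ie_i^*G}{G_{ii}},\qquad -\frac1{G_{ii}}=z+(BG_{S\setminus i}B)_{ii}.\tag{3.3}$$
The Ward identity is $GG^*=G^*G=\eta^{-1}\operatorname{Im}G$. For any finite set of vectors $v,v'$,
$$\eta\operatorname{Im}G(E+\mathrm i\eta)\quad\text{and}\quad\eta\max_{v,v'}|v^*G(E+\mathrm i\eta)v'|\quad\text{are non-decreasing in }\eta.\tag{3.4}$$
The first claim follows from the spectral theorem. The second follows by bounding $|v^*G^2v'|$ with Cauchy–Schwarz and the Ward identity.

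Now let $|S|=n$, let $\tilde G=G_S(z+h)$, and let $\mathsf D$ be the diagonal part of $\tilde G$. Write $\mathbb E_i$ for the average over $i\in S$. Since $\tilde G-G=hG\tilde G=\tilde G(h-h^2G)\tilde G$, the mean effect of a shift followed by a deletion is
$$\mathbb E_i\,G_{S\setminus i}(z+h)-G_S(z)=\tilde GY\tilde G,\qquad Y=h-n^{-1}\mathsf D^{-1}-h^2G.\tag{3.5}$$
We will always choose $h$ so that the first two terms of $Y$ nearly cancel.

### 3.5. The loop equation criterion

We use the following special case of [BH26, Theorem 1.9].

**Theorem 3.2 (Bourgade–Huang).** *Let $\beta>0$ be rational. Let $s_N(w)=\sum_\alpha(x_\alpha-w)^{-1}-\theta_N$, where $\{x_\alpha\}$ is a random configuration of at most $N$ real points and $\theta_N\in\mathbb R$. Suppose that for each $r\ge1$, uniformly for $w_1,\dots,w_r$ in compact subsets of $\mathbb C\setminus\mathbb R$,*
$$\mathbb E\bigg[\Big(s_N(w_1)^2+1+\tfrac{2-\beta}\beta s_N'(w_1)\Big)\prod_{j=2}^rs_N(w_j)+\frac2\beta\sum_{j=2}^r\partial_{w_j}\frac{s_N(w_1)-s_N(w_j)}{w_1-w_j}\prod_{l\ne1,j}s_N(w_l)\bigg]\to0.\tag{3.6}$$
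*Then $\sum_\alpha\delta_{x_\alpha}$ converges in law to $\mathrm{Sine}_\beta$ for the vague topology.*

## 4. The swapping sequence

Let $S_N=\{1,\dots,N\}$, and obtain $S_{n-1}$ from $S_n$ by deleting a uniformly random element. Each $S_n$ is a uniform subset of size $n$, and we take $S=S_k$. In this section we prove the following.

**Proposition 4.1.** *Suppose Assumption 2.1 holds, and fix $a>0$. For $z\in\mathbf D$ with $N\eta\ge N^a$, the bounds (2.2) hold, and $G=G_S(z)$ satisfies*
$$\big[\operatorname{Im}G\circ\overline{\operatorname{Im}G}\big]\prec1+N(N\eta)^{-3/2}.\tag{4.1}$$
*If Assumption 2.2 holds with $\beta=2$, then $\|\operatorname{Im}G\circ\operatorname{Im}G\|$ obeys the same bound.*

*Proof of Theorem 2.3.* For $1\le N\eta\le N^a$, Proposition 4.1 and (3.4) bound all entries of $G$ by $O_\prec(N^a)$. As $a$ is arbitrary, (2.2) follows. For an eigenpair $(\lambda,\psi)$, use $|\psi(x)|^2\le N^{-1}\operatorname{Im}G_{xx}(\lambda+\mathrm i/N)$. ∎

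To prove the proposition, fix $z$ and define
$$h=\frac1{km(z)},\qquad z_n=z-(n-k)h,\qquad m_n=\frac1{nh},\qquad d_n=\frac{\operatorname{Im}z_n}{|\operatorname{Im}h|}.$$
Then $d_n=d_k+n-k\asymp N\operatorname{Im}z_n$ and $cN^a\le d_n\le CN$. On the index set $S_n$, let
$$G_n=G_{S_n}(z_n),\qquad F_n=G_n-m_n\mathrm{Id},\qquad Q_n=G_n^\circ\circ\overline{G_n^\circ},$$
and let $f_n$ be the vector of diagonal entries of $F_n$.

Since $m_N=pm$ and $z_N=z-(1-p)/(pm)$, equation (2.1) is equivalent to $m_N\phi(z_N)=z_N-b$. Also $\phi(B)=0$ gives $(B-z_N)^{-1}=(B+z_N-b)/\phi(z_N)$. Hence
$$F_N=B/\phi(z_N),\qquad|\phi(z_N)|\asymp1.\tag{4.2}$$

Fix $0<\varepsilon\le a/20$ and put $K=N^\varepsilon$. Let $\mathcal E_n$ be the event that all entries of $F_l$ are at most $Kd_l^{-1/2}$ in modulus, for every $l\ge n$. By (4.2), $\mathcal E_N$ holds. We will show that on $\mathcal E_{n+1}$ the entries of $F_n$ are $O_\prec(d_n^{-1/2})$, uniformly in $n$. All estimates in Steps 2–5 are on this event. Martingale increments at time $l$ are multiplied by the indicator of $\mathcal E_l$.

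**Step 1: One swap.** Work on $\mathcal E_l$. Write $G=G_l$, $d=d_l$ and $\tilde G=G_{S_l}(z_{l-1})$, and let $i$ be the deleted index. We have $\|G\|,\|\tilde G\|\le CN/d$. By the Ward identity and $\tilde G=G(1+h\tilde G)$, every row and column of $G$ and $\tilde G$ has squared norm
$$\big(1+O(Kd^{-1/2})\big)\,l|m_l|^2/d\ \le\ CN/d.\tag{4.3}$$
By (3.3), on $S_{l-1}\times S_{l-1}$,
$$G_{l-1}=G+\Delta-R,\qquad\Delta=hG\tilde G,\qquad R=\tilde G^\circ e_ie_i^*\tilde G^\circ/\tilde G_{ii}.$$
From (4.3) and the definition of $\mathcal E_l$,
$$\|\Delta\|_{\rm S}\le C/d,\qquad\|\Delta\|\le CN/d^2,\qquad\|R\|_{\rm S}\le CK^2/d,\qquad\|R\|\le CN/d.\tag{4.4}$$
In particular the entries of $F_{l-1}$ are at most $2Kd^{-1/2}$, so (4.3) also holds for $G_{l-1}$.

Substituting $\tilde G^\circ=\tilde G-\mathsf D$ and using (3.5),
$$\mathbb E_i(\Delta-R)=\tilde GY\tilde G+l^{-1}(2\tilde G-\mathsf D).\tag{4.5}$$
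Since $h=1/(lm_l)$, expanding $\mathsf D^{-1}$ around $1/m_l$ gives
$$\Big\|Y-\frac{\operatorname{diag}(f_l)}{lm_l^2}\Big\|\le\frac{CK^2}{Nd},\qquad\|\tilde GY\tilde G\|_{\rm S}\le CKd^{-3/2}.\tag{4.6}$$

**Step 2: Entrywise squares.** Let $A\mapsto A^\#$ be entrywise conjugation or transposition, and let $W_l=G_l^\circ\circ(G_l^\circ)^\#$. Define $\tilde W$ in the same way from $\tilde G$. We claim that
$$[W_n]\prec K^2Nd_n^{-3/2}.\tag{4.7}$$

On $S_{l-1}\times S_{l-1}$, the difference $W_{l-1}-W_l$ agrees with
$$\Xi_l=\big((\Delta-R)\circ\tilde G^\#+\tilde G\circ(\Delta-R)^\#+R\circ R^\#-\Delta\circ\Delta^\#\big)^\circ .$$
Thus $W_n$ is a principal submatrix of $W_N+\sum_{l>n}\Xi_l$. By (3.1) and (4.4), $\|\Xi_l\|\le CK^2Nd^{-2}$ and $\|\tilde W-W_l\|\le CNd^{-2}$. By Cauchy–Schwarz, the absolute row and column sums of $W_l$ are bounded by the left side of (4.3), and hence so is $\|W_l\|$.

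A direct computation gives $\mathbb E_i(R\circ R^\#)=l^{-1}\tilde W(\mathsf D\mathsf D^\#)^{-1}\tilde W$. The diagonal entries of this matrix are $O(K^2d^{-2})$. Together with (4.5) and (4.6), this yields, in operator norm,
$$\mathbb E_i\Xi_l=\frac4lW_l+\frac{W_l^2}{l\,m_lm_l^\#}+O(K^2Nd^{-5/2}).$$
The matrix Azuma inequality bounds $\sum_{l>n}(\Xi_l-\mathbb E_i\Xi_l)$ by $O_\prec(K^2Nd_n^{-3/2})$. By (4.2) and Assumption 2.1, $[W_N]\prec N^{-1/2}\le CNd_n^{-3/2}$. So (3.2) gives
$$[W_n]\le O_\prec(K^2Nd_n^{-3/2})+\sum_{l>n}\Big(\frac1{d_l}+\frac{CK}{d_l^{3/2}}+\frac CN+\frac{C[W_l]}N\Big)[W_l].$$
Fix the event of overwhelming probability on which this holds at all times, with the factor $K^{1/2}$ in place of $O_\prec$. If
$$[W_l]\le K^3Nd_l^{-3/2}\tag{4.8}$$
for all $l>n$, then Lemma 3.1 applies with $A=K^{5/2}Nd_n^{-1/2}$ and gives (4.8) for $l=n$. By induction (4.8) holds throughout, and Lemma 3.1 then gives (4.7).

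If $\beta=2$, we may also let $\#$ be the identity or the adjoint. The formulas for $\Xi_l$ are unchanged, and now $\|W_N\|\prec N^{-1/2}$. The same induction, with $\|W_l^2\|\le\|W_l\|^2$ in place of (3.2), gives
$$\|W_n\|\prec K^2Nd_n^{-3/2}.\tag{4.9}$$

**Step 3: The trace.** Since $lm_l$ does not depend on $l$,
$$\operatorname{Tr}F_{l-1}-\operatorname{Tr}F_l=\operatorname{Tr}\Delta-(\tilde G^2)_{ii}/\tilde G_{ii}.$$
Take $\#$ to be transposition, so that $(\tilde G^2)_{ii}=\tilde G_{ii}^2+(\tilde W\mathbf 1)_i$. As a function of $i$, this is bounded by the left side of (4.3). By (4.8), its standard deviation is at most $CK^3Nd^{-3/2}$. The same bound on the standard deviation holds for $(\tilde G^2)_{ii}/\tilde G_{ii}$. By Freedman's inequality, the martingale part of $\operatorname{Tr}F_n$ is $O_\prec(K^3N/d_n)$.

By (3.5) and (4.6), the conditional mean of the increment is
$$\operatorname{Tr}\tilde GY\tilde G=\frac1{lm_l^2}\sum_x(\tilde G^2)_{xx}f_l(x)+O(K^2Nd^{-2}).$$
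Splitting $(\tilde G^2)_{xx}$ into its average and its fluctuation bounds this by
$$(d^{-1}+CKd^{-3/2})|\operatorname{Tr}F_l|+CK^4Nd^{-2}.$$
Since $\operatorname{Tr}F_N=0$, Lemma 3.1 gives
$$\operatorname{Tr}F_n\prec K^4N/d_n.\tag{4.10}$$

**Step 4: An inequality for the entries.** Define
$$\Gamma_l=\frac{G_l^\circ\operatorname{diag}(f_l)G_l^\circ}{lm_l^2},\qquad V_n=\frac1N\sum_{l>n}Q_l^2 .$$
Use (4.5), (4.6) and $m_{l-1}-m_l=m_l/(l-1)$. For $x,y\in S_{l-1}$, possibly equal, they give
$$(F_{l-1}-F_l)_{xy}=(\Gamma_l)_{xy}-(R-\mathbb E_iR)_{xy}+O\big(|(F_l)_{xy}|/N+K^2d^{-2}\big).$$
The martingale increment is $O(K^2/d)$. Since $\tilde G-G$ has entries $O(1/d)$, its conditional variance is at most $C(Q_l^2)_{xy}/N+Cd^{-3}$. The term $|(F_l)_{xy}|/N$ costs only a constant factor, by Gronwall's inequality. Freedman's inequality and (4.2) now give, for $x,y\in S_n$,
$$|(F_n)_{xy}|^2\prec d_n^{-1}+(V_n)_{xy}+\Big(\sum_{l>n}|(\Gamma_l)_{xy}|\Big)^2.\tag{4.11}$$

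**Step 5: Closing the estimate.** We use (4.11) three times. The matrix $Q_l$ has entries at most $CK^2/d_l$, and row and column sums at most $CN/d_l$. Its rows and columns therefore have norm at most $CK\sqrt N/d_l$. By (4.8), on $S_l$ we may write $Q_l=c_lJ+Q_l'$ with $|c_l|\le C/d_l$ and $\|Q_l'\|\le K^3Nd_l^{-3/2}$. Insert this for the middle factor of $Q_jQ_lQ_l$. For $n\le j\le l$, we obtain
$$(Q_jQ_l^2)_{xy}\le\frac{CN^2}{d_jd_l^2}\big(1+K^5d_l^{-1/2}\big)\le\frac{C'N^2}{d_jd_l^2}.$$
The same bound holds with $Q_j^\top$ in place of $Q_j$. Summing over $l>j$,
$$(Q_jV_j)_{xy}+(Q_j^\top V_j)_{xy}\le CN/d_j^2.\tag{4.12}$$

First, multiply (4.11) by $(Q_n)_{xy}$ and sum over $x,y$. We have
$$\|\Gamma_l\|_{\rm HS}\le CN^{-1}\|G_l^\circ\|\,\|f_l\|_\infty\|G_l^\circ\|_{\rm HS}\le CKNd_l^{-2}.$$
With (4.12), this gives
$$\|Q_n\|_{\rm HS}^2\prec\frac{N^2}{d_n^2}+\operatorname{Tr}(Q_n^\top V_n)+\frac{K^2}{d_n}\Big(\frac{KN}{d_n}\Big)^2\le\frac{CN^2}{d_n^2}.$$
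This holds at all earlier times as well, so $\operatorname{Tr}V_n\prec N/d_n$.

Second, sum (4.11) over $x=y$. The diagonal of $\Gamma_l$ is the vector $W_lf_l/(lm_l^2)$, with $\#$ the transposition. Split $W_l$ into a multiple of $J$ and a remainder of norm $[W_l]$. Then (4.8) and (4.10) bound the norm of this vector by $O_\prec(K^4\sqrt N d_l^{-2})$. Hence
$$\|f_n\|^2\prec N/d_n+K^8N/d_n^2\le CN/d_n .$$

Third, Cauchy–Schwarz now gives
$$|(\Gamma_l)_{xy}|\le CN^{-1}\|f_l\|\,(Q_l^2)_{xy}^{1/2}\prec d_l^{-1/2}\big((Q_l^2)_{xy}/N\big)^{1/2}.$$
As $\sum_l d_l^{-1}\le C\log N$, the inequality (4.11) reduces to
$$|(F_n)_{xy}|^2\prec d_n^{-1}+(V_n)_{xy}.\tag{4.13}$$
Apply (4.13) at a time $l>n$ to the second factor of $Q_l^2$. By (4.12),
$$(Q_l^2)_{xy}\prec N/d_l^2+(Q_lV_l)_{xy}\le CN/d_l^2 .$$
So $(V_n)_{xy}\prec1/d_n$, and (4.13) gives $(F_n)_{xy}\prec d_n^{-1/2}$.

It follows that $\mathbb P[\mathcal E_{n+1}\setminus\mathcal E_n]\le N^{-D}$ for every $D$ and large $N$. Thus $\mathcal E_k$ holds with overwhelming probability. Since $\varepsilon$ is arbitrary, this and (4.10) prove (2.2). Finally, expand $\operatorname{Im}G=(G-G^*)/2\mathrm i$ in the entrywise products of the proposition. Their diagonal parts are $O_\prec(1)$, and their off-diagonal parts are controlled by (4.7) and (4.9). This proves Proposition 4.1. ∎

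## 5. Gaussian comparison and proof of Theorem 2.4

Assumptions 2.1 and 2.2 are now in force, and $E$ is as in Theorem 2.4. Let $\nu_S^{\rm in}$ be the uniform law on the vectors $e_j$, $j\in S$. Let $\nu_S^{\rm out}$ be the uniform law on the vectors $Be_j$, $j\notin S$.

For either law $\nu$, let $\hat\nu$ be the centered Gaussian law with $\int vv^*d\hat\nu=\int vv^*d\nu$. We take it real if $\beta=1$ and circularly symmetric if $\beta=2$. Its covariance has norm at most $C/N$. By Gaussian hypercontractivity, for every matrix $H$ and $j\ge2$,
$$\Big\|v^*Hv-\int v^*Hv\,d\nu\Big\|_{L^j(\hat\nu)}+\|v^*Hv'\|_{L^j(\hat\nu\otimes\hat\nu)}\le\frac{Cj}N\|H\|_{\rm HS}.\tag{5.1}$$

Theorem 2.4 will follow from this comparison.

**Theorem 5.1 (Gaussian comparison).** *Fix $r\ge1$ and $C_0>0$, and let $\nu$ be $\nu_S^{\rm in}$ or $\nu_S^{\rm out}$. There is $c>0$ such that, for large $N$ and all $\omega_1,\dots,\omega_r$ with $|\omega_t-E|\le C_0/N$ and $|\operatorname{Im}\omega_t|\ge1/(C_0N)$,*
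$$\mathbb E\,\bigg|\int\prod_{t=1}^rv^*G_S(\omega_t)v\ d(\nu-\hat\nu)(v)\bigg|\le N^{-c}.$$

*Proof of Theorem 2.4.* Let $i$ be uniform in $S$ and let $\check S=S\setminus i$. It suffices to prove the theorem for $\check S$, because changing $k$ by one changes the scaling by a factor $1+O(1/N)$.

Write $m(E)=\varkappa(\theta+\mathrm i)$, where $\varkappa=\pi\varrho(E)$ and $\theta\in\mathbb R$. Let $z=E+w/(k\varkappa)$, with $w$ in a compact subset of $\mathbb C\setminus\mathbb R$. Define
$$s(w)=\frac{\operatorname{Tr}G_S(z)}{k\varkappa},\qquad\check s(w)=\frac{\operatorname{Tr}G_{\check S}(z)}{k\varkappa},\qquad g(w)=\frac{G_S(z)_{ii}}\varkappa,\qquad u(w)=-\frac1{g(w)}.$$
Thus $s(w)=\sum_\alpha(x_\alpha-w)^{-1}$ with $x_\alpha=k\varkappa(\lambda_\alpha-E)$. By (3.3),
$$\check s=s-g'/g,\qquad u=\varkappa\big(z+(BG_{\check S}B)_{ii}\big).\tag{5.2}$$
The Ward identity gives $|g'/g|\le1/|\operatorname{Im}w|$. By (2.2) and (3.4), $s,\check s\prec1$.

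**Step 1: Conditional means.** Given $S$, the vector $e_i$ has law $\nu_S^{\rm in}$, and $\mathbb E[g\mid S]=s$. Given $\check S$, the vector $Be_i$ has law $\nu^{\rm out}_{\check S}$. The restriction of $\sum_{j\notin\check S}Be_je_j^*B$ to $\check S$ is $(B^2)_{\check S}-B_{\check S}^2=\phi(B_{\check S})$. Since $\operatorname{Tr}B_{\check S}=0$,
$$\mathbb E[u\mid\check S]=\varkappa\Big(z+\frac{\phi(z)\operatorname{Tr}G_{\check S}+(k-1)(b-z)}{N-k+1}\Big).$$
Up to an error $O((1+|\check s|)/N)$, this is $c_1\check s+c_2$ with $c_1,c_2$ real and deterministic. Equation (2.1) at $E$ says that $c_1(\theta+\mathrm i)+c_2=-1/(\theta+\mathrm i)$. Therefore
$$\mathbb E[u\mid\check S]=\frac{\check s-2\theta}{1+\theta^2}+O\Big(\frac{1+|\check s|}N\Big).\tag{5.3}$$

**Step 2: Moment bounds.** Fix $j\ge1$ and put $A=1+\|s(w)\|_{L^{2j}}$. The Ward identity gives $\|G_S\|_{\rm HS}^2\le CN^2|s|$, and similarly for $\check S$. Expand the conditional central moments of $g$ and $u$, and apply Theorem 5.1 at $z$ and $\bar z$, followed by (5.1). This yields
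$$\|g-s\|_{L^{2j}}\le CA^{1/2},\qquad\Big\|u-\frac s{1+\theta^2}\Big\|_{L^{2j}}\le CA^{1/2}+\frac{CA}N .$$
Since $gu=-1$, Hölder's inequality gives $A^2\le CA^{3/2}+CA^2/N$, so $A\le C$. Hence all moments of $s,\check s,g,u$ are bounded uniformly in $N$. By Cauchy's formula, so are those of their derivatives and divided differences.

**Step 3: Passing to Gaussian weights.** Let $\hat g(w)=v^*G_S(z)v/\varkappa$ with $v\sim\hat\nu_S^{\rm in}$. Then
$$\hat g(w)=\sum_\alpha\frac{\xi_\alpha}{x_\alpha-w},$$
where the $\xi_\alpha$ are i.i.d. with law $\chi^2_\beta/\beta$, independent of $S$.

Let $\mathbf g$ be a finite list of values, derivatives and divided differences of $g$. The points may depend on $N$ within a fixed compact set. Define $\hat{\mathbf g}$ and $\mathbf s$ in the same way. By Theorem 5.1 and Cauchy's formula, each conditional mixed moment of $\mathbf g$ given $S$ differs from that of $\hat{\mathbf g}$ by $o(1)$ in probability.

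By (5.1) and Step 2, we have $\mathbb E[e^{|\hat{\mathbf g}|/C_1}\mid S]\le C_1$, outside an event whose probability is uniformly small for large $C_1$. The laws satisfying this bound form a compact set, and each is determined by its moments. So the bounded Lipschitz distance between the two conditional laws tends to zero in probability. With the uniform integrability from Step 2,
$$\mathbb E\,\Psi(\mathbf g,\mathbf s)-\mathbb E\,\Psi(\hat{\mathbf g},\mathbf s)\to0\tag{5.4}$$
for every continuous $\Psi$ of polynomial growth.

**Step 4: The loop equations.** Integration by parts gives $\mathbb E[(\xi_\alpha-1)\Phi]=\frac2\beta\mathbb E[\xi_\alpha\partial_{\xi_\alpha}\Phi]$. Summing against $(x_\alpha-w_1)^{-1}$,
$$\mathbb E\Big[(\hat g(w_1)-s(w_1))\Phi-\tfrac2\beta\mathcal D\Phi\Big]=0.\tag{5.5}$$
Here $\mathcal D$ is the derivation that annihilates $s$ and acts by
$$\mathcal D\hat g(w)=\frac{\hat g(w_1)-\hat g(w)}{w_1-w}.$$
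For $\delta>0$, set $\hat g_\delta(w)=\hat g(w)+\mathrm i\delta\operatorname{sign}(\operatorname{Im}w)$ and take
$$\Phi=\frac1{\hat g_\delta(w_1)}\prod_{j=2}^r\Big(s(w_j)-\frac{\hat g'(w_j)}{\hat g_\delta(w_j)}\Big).$$
The imaginary parts of $g(w)$ and $\hat g(w)$ have the sign of $\operatorname{Im}w$, so all denominators have modulus at least $\delta$. By (5.4), the identity (5.5) holds for $g$ up to $o(1)$. Since $|1/g_\delta-1/g|\le\delta|u|^2$, Step 2 shows that setting $\delta=0$ costs $O(\delta)$. Thus (5.5) holds up to $o(1)$ for $g$, with
$$\Phi=\frac{\Pi}{g(w_1)},\qquad\Pi=\prod_{j=2}^r\check s(w_j).$$

From (5.2) we compute
$$\frac{g-s}g=1+\check su-u',\qquad\mathcal D\frac1{g(w_1)}=-u'(w_1),\qquad\frac{\mathcal D\check s(w)}{g(w_1)}=-\partial_w\frac{u(w_1)-u(w)}{w_1-w}.$$
Let $\Pi_j$ be the product $\Pi$ without the factor $\check s(w_j)$. We obtain
$$\mathbb E\bigg[\Big(1+\check su+\tfrac{2-\beta}\beta u'\Big)(w_1)\,\Pi+\frac2\beta\sum_{j=2}^r\Pi_j\,\partial_{w_j}\frac{u(w_1)-u(w_j)}{w_1-w_j}\bigg]\to0.$$
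This expression is affine in $u$, with coefficients determined by $\check S$. We may therefore replace $u$ by its conditional mean (5.3). After multiplication by $1+\theta^2$, the result is (3.6) for $s_N=\check s-\theta$. The convergence is uniform on compact sets, since the points were allowed to depend on $N$.

Theorem 3.2 gives convergence in law. The number of points in a fixed interval is at most $C\operatorname{Im}\check s(\mathrm i)$, which has bounded moments. So the correlation measures converge as well. ∎

It remains to prove Theorem 5.1.

### 5.1. Bounds for the test vectors

**Lemma 5.2.** *Let $v,v'$ be distinct atoms of $\nu\in\{\nu_S^{\rm in},\nu_S^{\rm out}\}$. For fixed $a>0$ and $z\in\mathbf D$ with $N\eta\ge N^a$, uniformly over the atoms,*
$$v^*G_Sv=m_\nu(z)+O_\prec((N\eta)^{-1/2}),\qquad v^*G_Sv'\prec(N\eta)^{-1/2}.$$
*Here $m_\nu=m$ in the first case and $m_\nu=-z-1/m$ in the second. For $\eta\ge c/N$, both forms are $O_\prec(1)$.*

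*Proof.* For $\nu_S^{\rm in}$ this is (2.2). For $\nu_S^{\rm out}$, let $I$ be a uniform pair of indices outside $S$, so that $S\cup I$ is a uniform subset. The $2\times2$ block of $G_{S\cup I}$ on $I$ is the inverse of $B_I-z-(BG_SB)_I$. Apply (2.2) to this block, and take a union bound over $I$. The last claim follows from (3.4). ∎

### 5.2. Bounds for a single swap

Fix $r$, and set $L=\lceil N^{1/(4r)}\rceil$ and $a=1/(32r^2)$. We use the sets $S_n$ for $k\le n\le k+L$, and now put
$$h=\frac1{km(E)},\qquad z_n=E+\mathrm iN^{-1+a}-(n-k)h,\qquad\eta_n=\operatorname{Im}z_n,\qquad d_n=N\eta_n .$$
Then $d_n\asymp N^a+n-k\le CN^{1/4}$. Define
$$G_n(\zeta)=G_{S_n}(z_n+\zeta),\qquad\Omega_n=\int_0^1\operatorname{Im}G_n(\mathrm it)\,\frac{dt}{t+\eta_k}.$$
The measure in this integral has mass $O(\log N)$. We will measure all increments relative to the weight $\Omega_n$.

Fix $n>k$, drop it from the notation, and work on $\mathbb C^{S_n}$. Call $\zeta$ *admissible* if it lies within distance $\eta/2$ of the segment $\mathrm i[0,1]$. We have $\Omega\succeq\int_0^1|G(\mathrm it)|^2dt\succeq c|G(0)|$. Hence for admissible $\zeta$,
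$$|G(\zeta)|+|G(\zeta+h)|\preceq C\Omega,\tag{5.6}$$
and all these matrices commute. The local law gives
$$\max_j\Omega_{jj}\prec1,\qquad\|\Omega\|\prec N/d,\qquad\|\Omega\|_{\rm HS}\prec Nd^{-1/2}.\tag{5.7}$$
Let $i$ be the next deleted index, and let $\mathbf y=\Omega^{1/2}e_i$. Then $\|\mathbf y\|\prec1$ and $\mathbb E_i\mathbf y\mathbf y^*=\Omega/n$.

**Lemma 5.3.** *Simultaneously for all matrices $H$,*
$$\operatorname{Var}_i(\mathbf y^*H\mathbf y)\prec d^{-3/2}\|H\|_{\rm HS}^2 .$$
*If $\beta=2$, the same bound holds for $\mathbb E_i|\mathbf y^\top H\mathbf y|^2$.*

*Proof.* As $i$ varies, the matrices $\mathbf y\mathbf y^*$ have Gram matrix $\Omega\circ\bar\Omega$. By duality, it suffices to show $f^*(\Omega\circ\bar\Omega)f\prec Nd^{-3/2}$ for all unit vectors $f\perp\mathbf 1$.

Write $I_t=\operatorname{Im}G(\mathrm it)$. We bound $f^*(I_t\circ\bar I_{t'})f$ for $t\le t'$; the other order is symmetric. If $\eta+t'\ge d^{1/2}\eta$, then (3.1) gives $\|I_t\circ\bar I_{t'}\|\prec(\eta+t')^{-1}\le Nd^{-3/2}$. Otherwise use $I_t\preceq\eta^{-1}(\eta+t')I_{t'}$, which follows from (3.4). By (4.1),
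$$f^*(I_t\circ\bar I_{t'})f\prec\frac{\eta+t'}\eta\Big(1+\frac N{(N(\eta+t'))^{3/2}}\Big)\le d^{1/2}+Nd^{-3/2}\le CNd^{-3/2}.$$
Now integrate over $t,t'$. For the second claim, the vectors $\mathbf y\otimes\mathbf y$ have Gram matrix $\Omega\circ\Omega$. The same argument applies to all unit vectors $f$, by the last part of Proposition 4.1. ∎

For admissible $\zeta$, let $\tilde G=G(\zeta+h)$ and $O=\Omega^{-1}\tilde G$. Then $\|O\|\le C$ by (5.6). By (3.3),
$$G_{n-1}(\zeta)-G_n(\zeta)=\Omega^{1/2}Z\Omega^{1/2},\qquad Z=Z^0+Z^1,\qquad Z^0=hOG(\zeta),\qquad Z^1=-\frac{O\mathbf y\mathbf y^*O}{\tilde G_{ii}}.\tag{5.8}$$

**Lemma 5.4.** *Simultaneously for all admissible $\zeta$ and all $H$,*

*(a) $\|Z^0\|\prec d^{-1}$, $\ \|\mathbb E_iZ\|\prec d^{-3/2}$, and $\|\mathbb E_iZ\|_{\rm HS}\prec d^{-1}$;*

*(b) $\max_i\|Z\|_{\rm HS}\prec1$ and $\|\mathbb E_iZ^*Z\|+\|\mathbb E_iZZ^*\|\prec d^{-1}$;*

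*(c) $\mathbb E_i|\operatorname{Tr}ZH|^2\prec d^{-3/2}\|H\|_{\rm HS}^2$.*

*The same bounds hold for integrals of $Z$ and $Z^*$ over admissible $\zeta$ against deterministic complex measures of mass $O(\log N)$.*

*Proof.* Let $\eta'=\operatorname{Im}(z_n+\zeta)\ge\eta/2$. Both $G(\zeta)$ and $\tilde G$ have operator norm $O(1/\eta')$ and Hilbert–Schmidt norm $O_\prec(\sqrt{N/\eta'})$. This gives $\|Z^0\|\prec d^{-1}$ and $\|Z^0\|_{\rm HS}\prec d^{-1/2}$. Part (b) then follows from (5.7) and (5.8).

The local law and the Lipschitz continuity of $m$ give $\tilde G_{ii}=m(E)+O_\prec((N\eta')^{-1/2}+\eta')$. Also $n/k=1+O(\eta')$. So the matrix $Y$ of (3.5) satisfies
$$\|Y\|\prec N^{-1}\big((N\eta')^{-1/2}+\eta'\big).$$
By (3.5) and (5.6), $\mathbb E_iZ$ equals $|\tilde G|^{1/2}Y|\tilde G|^{1/2}$ multiplied on each side by a bounded matrix. Hölder's inequality for Schatten norms gives
$$\|\mathbb E_iZ\|\le C\|Y\|\|\tilde G\|\prec d^{-3/2}+N^{-1},\qquad\|\mathbb E_iZ\|_{\rm HS}\le C\|Y\|\|\tilde G\|_{\rm HS}\prec d^{-1}+N^{-1/2}.$$
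Since $d\le CN^{1/4}$, this proves (a).

For (c), the mean is controlled by (a). It remains to bound the variance of $\mathbf y^*OHO\mathbf y/\tilde G_{ii}$. Up to $O_\prec(d^{-1/2})$, the factor $1/\tilde G_{ii}$ is a bounded number independent of $i$. By Lemma 5.3 and (5.7), the numerator has variance $O_\prec(d^{-3/2}\|H\|_{\rm HS}^2)$ and second moment $O_\prec(d^{-1}\|H\|^2_{\rm HS})$. This gives (c).

Each bound concerns a seminorm or its square, so the last claim follows from the triangle inequality. ∎

### 5.3. Propagation of moment tensors

Let $\sigma=\nu-\hat\nu$, where $\nu$ is $\nu^{\rm in}_{S_{k+L}}$ or $\nu^{\rm out}_{S_{k+L}}$. This signed measure is held fixed during the last $L$ swaps.

**Lemma 5.5.** *For $1\le\ell\le r$, with $\mathbf x=\Omega_k^{1/2}v$,*
$$\mathbb E\,\Big\|\int(\mathbf x\otimes\bar{\mathbf x})^{\otimes\ell}\,d\sigma(v)\Big\|^2\prec L^{-1/2}.$$

The bound is set by the initial scale $L$ and not by the much smaller final scale $N^a$. This is what will let us reach individual eigenvalues.

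*Proof.* The evolution of this tensor involves its partial traces, so we follow those too. Let $\mathcal A$ consist of the sequences $n\mapsto G_n(\mathrm it)$ and $n\mapsto\eta_nG_n(\mathrm it)^2$ for $t\in[0,1]$, together with their adjoints. For $0\le q\le\ell$ and $\mathbf A=(A^1,\dots,A^q)\in\mathcal A^q$, set
$$\mathcal T_n(\mathbf A)=\int\prod_{j=1}^q(v^*A_n^jv)\ (\mathbf x\otimes\bar{\mathbf x})^{\otimes(\ell-q)}\,d\sigma(v),\qquad\mathbf x=\Omega_n^{1/2}v .$$
We call the $2(\ell-q)$ tensor factors *slots*; half are of type $\mathbf x$ and half of type $\bar{\mathbf x}$. Define
$$\mathfrak X_n=\max_{0\le q\le\ell}\ \sup_{\mathbf A\in\mathcal A^q}\ d_n^{(\ell-q)/2}\,\mathbb E\|\mathcal T_n(\mathbf A)\|^2 .$$
We will show that $\mathfrak X_{k+L}\prec L^{-1/2}$ and that, for any $\varepsilon>0$ and large $N$,
$$\mathfrak X_{n-1}\le(1+N^\varepsilon d_n^{-5/4})\,\mathfrak X_n+N^{-10}.\tag{5.9}$$
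Since $\sum_nd_n^{-5/4}\le CN^{-a/4}$, these two bounds imply the lemma.

**Step 1: The initial bound.** At $n=k+L$ we have $d_n\asymp L$. By Lemma 5.2 and Cauchy's formula, each $v^*A_n^jv$ equals a bounded constant plus $O_\prec(L^{-1/2})$ on the atoms of $\nu$. Moreover $v^*\Omega_nv'\prec L^{-1/2}$ for distinct atoms, and $v^*\Omega_nv\prec1$. By (5.1), the corresponding moment bounds hold under $\hat\nu$, with the same constants.

If $q=\ell$, the constants cancel in $\sigma$, and $|\mathcal T_n|^2\prec L^{-1}$. If $q<\ell$, treat $\nu$ and $\hat\nu$ separately. The squared norm of each part is a double integral containing the factor $|v^*\Omega_nv'|^{2(\ell-q)}$. Hence $\|\mathcal T_n\|^2\prec L^{-(\ell-q)}+N^{-1}$. By the choice of $L$, this gives $\mathfrak X_{k+L}\prec L^{-1/2}$.

**Step 2: Expansion of one swap.** Fix $n$ and $\mathbf A$. By (5.8),
$$\Omega_{n-1}=\Omega^{1/2}(1+Z)\Omega^{1/2},\qquad A^j_{n-1}=c_j\big(A_n^j+\Omega^{1/2}Z_j\Omega^{1/2}\big),\qquad0<c_j\le1,$$
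where $Z$ is Hermitian and $Z,Z_j$ satisfy Lemma 5.4. For $A^j_n=\eta_nG_n(\mathrm it)^2$, this uses Cauchy's formula on the circle of radius $\eta_n/2$ about $\mathrm it$, and $c_j=\eta_{n-1}/\eta_n$.

For $I\subset\{1,\dots,q\}$, let $\mathcal U_I=\mathcal T_n((A^j)_{j\notin I})$, and let $\mathcal U=\mathcal U_\emptyset$. Let $\mathcal V_I$ be obtained from $\mathcal U_I$ by contracting one pair $\mathbf x\otimes\bar{\mathbf x}$ to $\mathbf x^*Z_j\mathbf x$ for each $j\in I$. Set
$$\mathcal V=\sum_{I\ne\emptyset}\mathcal V_I,\qquad\mathcal K=\big((1+Z)\otimes(1+\bar Z)\big)^{\otimes(\ell-q)}-1 .$$
Dropping the factors $c_j$, we have
$$\|\mathcal T_{n-1}(\mathbf A)\|^2\le\big\langle\mathcal U+\mathcal V,\,(1+\mathcal K)(\mathcal U+\mathcal V)\big\rangle.\tag{5.10}$$
The tensors $\mathcal U_I$ do not depend on $i$. Put $\mathfrak u=d^{-(\ell-q)/2}\mathfrak X_n$. By the definition of $\mathfrak X_n$,
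$$\mathbb E\|\mathcal U_I\|^2\le d^{-|I|/2}\mathfrak u,\qquad\mathbb E\|\mathcal T_n(\mathbf A,A')\|^2\le d^{1/2}\mathfrak u\quad(A'\in\mathcal A,\ q<\ell).\tag{5.11}$$

We work on the $S_n$-measurable event where the bounds of Section 5.2 hold with an arbitrarily small power of $N$ in place of $\prec$. Its complement contributes at most $N^{-10}$ to (5.9).

**Step 3: Terms containing $\mathcal V$.** Lemma 5.4(b) gives $\|\mathcal K\|\prec1$. Telescoping over the slots, it also gives $\mathbb E_i\|\mathcal K\mathcal U\|^2\prec d^{-1}\|\mathcal U\|^2$. Using (c) for one contraction and (b) for the others,
$$\mathbb E_i\|\mathcal V_I\|^2\prec d^{-3/2}\|\mathcal U_I\|^2 .$$

Next, $\|\mathbb E_i\mathcal V_I\|\le\|\mathbb E_i\bigotimes_{j\in I}Z_j\|_{\rm HS}\,\|\mathcal U_I\|$. If $|I|=1$, the first factor is $O_\prec(d^{-1})$ by (a). If $|I|\ge2$, let $i'$ be an independent copy of $i$. Then
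$$\Big\|\mathbb E_i\bigotimes_{j\in I}Z_j\Big\|_{\rm HS}^2=\mathbb E_{i,i'}\prod_{j\in I}\operatorname{Tr}\big(Z_j(i)Z_j(i')^*\big)\prec d^{-3/2},$$
by Cauchy–Schwarz and (c) for two factors, and (b) for the rest.

Take full expectations and apply (5.11). The terms of (5.10) that contain $\mathcal V$ satisfy
$$\mathbb E\langle\mathcal U,\mathcal V\rangle\prec d^{-5/4}\mathfrak u,\qquad\mathbb E\langle\mathcal K\mathcal U,\mathcal V\rangle\prec d^{-3/2}\mathfrak u,\qquad\mathbb E\langle\mathcal V,(1+\mathcal K)\mathcal V\rangle\prec d^{-2}\mathfrak u .$$

**Step 4: The term $\langle\mathcal U,\mathcal K\mathcal U\rangle$.** This vanishes if $q=\ell$. Otherwise expand $\mathcal K$. The terms acting on one slot have conditional mean of norm $O_\prec(d^{-3/2})$, by (a). In the remaining terms, split each $Z$ as $Z^0+Z^1$. Those with at most one factor $Z^1$ have conditional mean of norm $O_\prec(d^{-2})$, since $\|Z^0\|+\|\mathbb E_iZ^1\|\prec d^{-1}$.

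Consider a term with $Z^1$ in at least two slots, and choose two of them. The operators in the other slots have norm $O_\prec(1)$. By (5.8), $Z^1$ is an integral of rank-one matrices built from the vectors $O\mathbf y$ and $O^*\mathbf y$. By Cauchy–Schwarz, it therefore suffices to bound $\mathbb E\|\mathcal U'\|^2$, where $\mathcal U'$ is the contraction of $\mathcal U$ in the two slots against $O_1\mathbf y$ and $O_2\mathbf y$. (A vector is conjugated in a slot of type $\bar{\mathbf x}$.) Here each $O_j$ is $\Omega^{-1}G(\mathrm it_j+h)$ or its adjoint, with $t_1,t_2\in[0,1]$ fixed.

Suppose $\beta=2$ and the two slots have the same type. Up to conjugation, the entries of $\mathcal U'$ have the form $\mathbf y^\top H\mathbf y$, with $\sum\|H\|_{\rm HS}^2\le C\|\mathcal U\|^2$. Lemma 5.3 gives $\mathbb E_i\|\mathcal U'\|^2\prec d^{-3/2}\|\mathcal U\|^2$.

Suppose next that the slots have opposite types. This also covers every pair when $\beta=1$, because then $\mathbf x,\mathbf y$ are real and $\bar O=O^*$. The entries of $\mathcal U'$ now have the form $\mathbf y^*H\mathbf y$, so Lemma 5.3 gives
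$$\mathbb E_i\|\mathcal U'\|^2\prec d^{-3/2}\|\mathcal U\|^2+\|\mathbb E_i\mathcal U'\|^2 .$$
The mean $\mathbb E_i\mathcal U'$ replaces the two slots by the scalar $n^{-1}\mathbf x^*O_2\Omega O_1^*\mathbf x$. Removing the shift $h$ changes each $O_j$ by $O(1/d)$ in norm. By (5.7), this changes $\mathbb E_i\mathcal U'$ by $O_\prec(d^{-3/2}\|\mathcal U\|)$. The scalar then becomes $(n\eta)^{-1}v^*(\eta G_1G_2)v$, where each $G_j$ is $G(\mathrm it_j)$ or its adjoint. Now
$$\eta\,G(\mathrm it)G(\mathrm it')^*=\frac{\eta\,\big(G(\mathrm it)-G(\mathrm it')^*\big)}{\mathrm i(2\eta+t+t')},\qquad\eta\,G(\mathrm it)G(\mathrm it')=\int_0^1\eta\,G\big(\mathrm i\lambda t+\mathrm i(1-\lambda)t'\big)^2\,d\lambda .$$
So $\eta G_1G_2$ is an integral of members of $\mathcal A$ against a deterministic measure of mass at most 1. Since $n\eta\asymp d$, the second bound of (5.11) shows that this part contributes at most $Cd^{-2}d^{1/2}\mathfrak u$.

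Altogether $\mathbb E\langle\mathcal U,\mathcal K\mathcal U\rangle\prec d^{-3/2}\mathfrak u$. Insert Steps 3 and 4 into (5.10) and use $d_{n-1}\le d_n$. This proves (5.9). ∎

### 5.4. Proof of the Gaussian comparison

Let $S=S_k$ and define
$$H_t=G_S(\omega_t)-G_S(z_k)=(\omega_t-z_k)\,G_S(\omega_t)G_S(z_k).$$
By Lemma 5.2 and the Ward identity, $\|G_S(\omega_t)\|_{\rm HS}\prec N$. By Lemma 5.2 and (5.1),
$$v^*G_S(\omega_t)v\prec1,\qquad v^*G_S(z_k)v=m_\nu(z_k)+O_\prec(N^{-a/2}),$$
both on the atoms of $\nu_S$ and in every $L^j(\hat\nu_S)$. We may thus replace each factor in Theorem 5.1 by $m_\nu(z_k)+v^*H_tv$, at a cost of $O_\prec(N^{-a/2})$. After expanding the product and relabeling, it suffices to bound
$$\int\prod_{t=1}^\ell v^*H_tv\ d(\nu_S-\hat\nu_S),\qquad1\le\ell\le r.\tag{5.12}$$

By Wick's formula, (5.12) is the integral against $\nu_S^{\otimes\ell}$ of a fixed polynomial in the forms $v^*H_tv'$. These forms are $O_\prec(1)$ on the atoms of both $\nu_S$ and $\nu_{S_{k+L}}$. The two laws differ by $O(L/N)$ in total variation. So we may replace $\nu_S-\hat\nu_S$ by $\sigma$, at a cost of $O_\prec(L/N)$.

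Finally, $v^*H_tv=\mathbf x^*\Omega_k^{-1}H_t\mathbf x$ with $\mathbf x=\Omega_k^{1/2}v$. Since $|G_S(z_k)|\preceq C\Omega_k$,
$$\|\Omega_k^{-1}H_t\|_{\rm HS}\le C|\omega_t-z_k|\,\|G_S(\omega_t)\|_{\rm HS}\prec N^a .$$
Cauchy–Schwarz and Lemma 5.5 give
$$\mathbb E\,\Big|\int\prod_{t=1}^\ell v^*H_tv\,d\sigma\Big|\prec N^{ar}L^{-1/4}\le N^{-1/(32r)} .$$
This proves Theorem 5.1, and with it Theorem 2.4. ∎

## Appendix A. Verification for structured frames

*Proof of Corollary 2.5.* (a) Equiangularity means $|B_{ij}|^2=1/(N-1)$ for $i\ne j$. Then $B\circ\bar B=(J-\mathrm{Id})/(N-1)$, so Assumption 2.1 holds.

(b) The Paley conference matrix $\mathsf C$, indexed by $\mathbb F_q\cup\{\infty\}$, is real symmetric with $\mathsf C^2=q\,\mathrm{Id}$. Thus $B=\mathsf C/\sqrt q$ falls under (a). The restriction of $\mathsf C$ to $\mathbb F_q$ is the $\pm1$ adjacency matrix of the Paley graph. The signed permutations preserving $\mathsf C$ act transitively on its indices. So the conditional law of the spectrum of $B_S$ given $j\notin S$ does not depend on $j$, and it equals the unconditional law. Take $j=\infty$.

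(c) Here $U$ is unitary with entries of modulus $N^{-1/2}$, and
$$B=\sum_{j=1}^N\epsilon_ju_ju_j^*,\qquad u_j=U^*e_j,\qquad\epsilon_j=\frac{\mathbf 1\{j\in R\}-\gamma}{\sqrt{\gamma(1-\gamma)}} .$$
First let the rows be included independently with probability $\gamma$. The event $|R|=M$ has probability at least $cN^{-1/2}$, so bounds of overwhelming probability survive conditioning on it.

Hoeffding's inequality gives $\max_{x,y}|B_{xy}|\le N^{-1/2}\log N$ with overwhelming probability. Let $B_{<j}$ denote the sum of the first $j-1$ terms, which has bounded norm. Then
$$B\circ\bar B=\frac{J}{N^2}\sum_j\epsilon_j^2+\sum_j\epsilon_j\Big((u_ju_j^*)\circ\overline{B_{<j}}+B_{<j}\circ\overline{u_ju_j^*}\Big).$$
The first term equals $J/N$ when $|R|=M$. The second is a matrix martingale whose increments have norm $O(1/N)$, by (3.1). By the matrix Azuma inequality, its norm is at most $N^{-1/2}\log N$ with overwhelming probability. This verifies Assumption 2.1.

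If $U$ is real, then $\beta=1$. If $U$ is the Fourier matrix, decompose $B\circ B$ in the same way. The first term is now $\sum_j\epsilon_j^2(u_j\circ u_j)(u_j\circ u_j)^*$. It has norm $O(1/N)$, because $u_j\circ u_j=N^{-1/2}u_{2j}$ and $j\mapsto2j$ is at most two-to-one modulo $N$. So Assumption 2.2 holds with $\beta=2$.

Theorem 2.4 applies along every sequence of row sets $R$ satisfying these bounds. Averaging over $R$ completes the proof. ∎

## References

[AF14] G. W. Anderson and B. Farrell. Asymptotically liberating sequences of random unitary matrices. *Adv. Math.* 255, 2014.

[BH26] P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.

[BY17] P. Bourgade and H.-T. Yau. The eigenvector moment flow and local quantum unique ergodicity. *Comm. Math. Phys.* 350, 2017.

[Col05] B. Collins. Product of random projections, Jacobi ensembles and universality problems arising from free probability. *Probab. Theory Related Fields* 133, 2005.

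[DY24] S. Dubova and K. Yang. Quantum diffusion and delocalization in one-dimensional band matrices via the flow method. Preprint, 2024.

[EF13] L. Erdős and B. Farrell. Local eigenvalue density for general MANOVA matrices. *J. Stat. Phys.* 152, 2013.

[Far11] B. Farrell. Limiting empirical singular value distribution of restrictions of discrete Fourier transform matrices. *J. Fourier Anal. Appl.* 17, 2011.

[FJ22] Z. Fan and I. M. Johnstone. Tracy-Widom at each edge of real covariance and MANOVA estimators. *Ann. Appl. Probab.* 32, 2022. arXiv:1707.02352.

[FMPW26] Z. Fan, R. Ma, E. Paquette and Z. Wang. Anisotropic local law for non-separable sample covariance matrices. arXiv:2602.17960.

[Fre75] D. A. Freedman. On tail probabilities for martingales. *Ann. Probab.* 3, 1975.

[GH24] V. Gorin and J. Huang. Dynamical loop equation. *Ann. Probab.* 52, 2024.

[HK26] J. Henheik and A. Knowles. Bernoulli flow for Erdős–Rényi graphs. arXiv:2609.15566.

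[HL19] J. Huang and B. Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general β and potentials. *Probab. Theory Related Fields* 175, 2019.

[HZG17] M. Haikin, R. Zamir and M. Gavish. Random subsets of structured deterministic frames have MANOVA spectra. *Proc. Natl. Acad. Sci. USA* 114, 2017. arXiv:1701.01211.

[Kun23a] D. Kunisky. Generic MANOVA limit theorems for products of projections. arXiv:2301.09543.

[Kun23b] D. Kunisky. Spectral pseudorandomness and the road to improved clique number bounds for Paley graphs. arXiv:2303.16475.

[LS16] J. O. Lee and K. Schnelli. Tracy-Widom distribution for the largest eigenvalue of real sample covariance matrices with general population. *Ann. Appl. Probab.* 26, 2016.

[MM26] R. Ma and T. Misiakiewicz. The anisotropic local law for sample covariance matrices under quadratic-form concentration. arXiv:2609.09440.

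[MMP19] M. Magsino, D. G. Mixon and H. Parshall. Kesten-McKay law for random subensembles of Paley equiangular tight frames. arXiv:1905.04360.

[NV21] J. Najnudel and B. Virág. The bead process for beta ensembles. *Probab. Theory Related Fields* 179, 2021.

[Tro12] J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12, 2012.

[vSW19] P. von Soosten and S. Warzel. Random characteristics for Wigner matrices. *Electron. Commun. Probab.* 24, 2019.

[Wac80] K. W. Wachter. The limiting empirical measure of multiple discriminant ratios. *Ann. Statist.* 8, 1980.
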